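\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,times,hyperref}
\title{Reaching the Soundness Barrier:\\ A Degree-Free Analysis of the Cube versus Cube Test}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Div}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
In the cube versus cube test, a table assigns a polynomial of degree at most $d$ to every $3$-dimensional affine subspace of $\Ff_q^n$, and the verifier compares the entries of two random cubes on a plane that they share. Minzer and Zheng proved that this test has soundness $O(d^6/q)$, and Bhangale and Richelson later obtained $O(d/q)$ for the plane versus plane test.

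We show that the cube versus cube test has soundness $O(1/q)$ for every $d<q$. More precisely, if a table passes with probability $\eps$, then one polynomial of degree at most $d$ agrees with an $\eps-1/q-O(\sqrt d/q^{3/2})$ fraction of its entries. The term $1/q$ is necessary, so the threshold is $(1+o(1))/q$ whenever $d=o(q)$. The same proof improves the soundness of the plane versus plane test to $O(\sqrt d/q)$, and an example shows that the exponent of $d$ in this bound cannot be lowered.
\end{abstract}

\section{Introduction}
\subsection{Low degree testing}
Algebraic constructions of Probabilistically Checkable Proofs encode a witness as a polynomial $f\colon\Ff_q^n\to\Ff_q$ of total degree at most $d$, and the verifier has to check this encoding with very few queries~\cite{RSu,ALMSS}. To get by with two queries, one asks the prover for the restrictions of $f$ to all affine subspaces of some small dimension, and compares two of them where they overlap.

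We are mainly concerned with dimension three. A \emph{cubes table} $T$ assigns to each $3$-dimensional affine subspace $C\subseteq\Ff_q^n$ a polynomial $T(C)$ on $C$ of degree at most $d$. The \emph{cube versus cube test} runs as follows:
\begin{enumerate}
\item Sample a uniformly random affine plane $U\subseteq \Ff_q^n$.
\item Sample cubes $C_1,C_2\supseteq U$ uniformly and independently.
\item Accept if $T(C_1)|_U=T(C_2)|_U$.
\end{enumerate}
The \emph{plane versus plane test} of Raz and Safra~\cite{RS} is the same procedure one dimension lower: it reads a \emph{planes table} and compares two planes on a line. For either kind of table we write $\eps(T)$ for the acceptance probability, and
\[
\agr(T)=\max_{\deg g\le d}\ \Pr_C\big[T(C)=g|_C\big]
\]
for the best agreement with a global polynomial. The \emph{soundness} of the test is the threshold above which $\eps(T)$ forces $\agr(T)=\Omega(\eps(T))$.

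Raz and Safra~\cite{RS} proved that the plane versus plane test has soundness $\poly(n,d)/q^{\Omega(1)}$, and Moshkovitz and Raz~\cite{MR} showed that the exponent of $q$ can be taken to be $1/8$. Bhangale, Dinur and Livni Navon~\cite{BDN} turned to cubes. For the version of the test in which the cubes share a point, they obtained $\poly(d)/q^{1/2}$. Minzer and Zheng~\cite{MZ} then reached the right power of $q$: for the test above, $\eps(T)\ge 10^7d^6/q$ implies $\agr(T)=\Omega(\eps(T))$. More recently, Bhangale and Richelson~\cite{BR} proved that planes suffice for this, and that the plane versus plane test has soundness $O(d/q)$. Lines behave differently. Following~\cite{AS,HKSS}, Dao, Kominers, Thaler and Zheng~\cite{DKTZ} showed that the line versus point test has soundness $O((d/q)^{1/3})$ and that the exponent $1/3$ is optimal.

To our knowledge, no bound below the order $d/q$ was known for planes or for cubes, while the lower bound described in~\cite{MZ} is only $\Omega(1/q)$. The quantity $d/q$ is a natural obstacle, as it is the probability with which two distinct polynomials can collide at a random point. Our main theorem shows that it plays no role in the threshold for cubes. Throughout, $q$ is any prime power, $1\le d<q$, and all implicit constants are absolute.

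\begin{theorem}\label{th:main}
For every $n\ge4$ and every cubes table $T$ over $\Ff_q^n$,
\[
\agr(T)\ \ge\ \eps(T)-\frac1q-O\!\left(\frac{\sqrt d}{q^{3/2}}\right).
\]
\end{theorem}

In particular, there is a constant $c$ such that $\eps(T)\ge c/q$ implies $\agr(T)\ge\eps(T)/2$, for all $d<q$. If $d=o(q)$, then $\eps(T)\ge(1+\gamma)/q$ already implies $\agr(T)=\Omega_\gamma(\eps(T))$, for any fixed $\gamma>0$. Our argument also improves the bound of~\cite{BR} for planes.

\begin{theorem}\label{th:planes}
For every $n\ge3$ and every planes table $T$ over $\Ff_q^n$,
\[
\agr(T)\ \ge\ \eps(T)-O\!\left(\frac{\sqrt d}{q}\right).
\]
\end{theorem}

Requiring the two queried subspaces to be distinct can only lower $\eps(T)$, so both theorems hold under that convention as well. We complement them with two examples.

\begin{theorem}\label{th:lower}\leavevmode
\begin{enumerate}
\item For every $n\ge4$ there is a cubes table with $\eps(T)\ge 1/q-O(q^{-2})$ and $\agr(T)=O(q^{-3/2})$.
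\item If $q$ is a square and $d$ divides $q-1$, then for every $n\ge3$ there is a planes table with $\eps(T)\ge d/(2q^{3/2})-O(q^{-2})$ and $\agr(T)=O(1/q)$.
\end{enumerate}
\end{theorem}

The first item sharpens the constant in the lower bound of~\cite{MZ}. Together with Theorem~\ref{th:main}, it shows that the soundness of the cube versus cube test is $\Theta(1/q)$ for all $d<q$, and $(1+o(1))/q$ for $d=o(q)$. Taking $d=(q-1)/2$ in the second item gives $\eps(T)=\Omega(\sqrt d/q)$ with $\agr(T)=O(\eps(T)^2)$. Thus no bound $O(d^{b}/q)$ with $b<1/2$ holds for planes over all fields, and cubes are the smallest subspaces for which the threshold is free of $d$. We do not know whether Theorem~\ref{th:planes} is tight for intermediate degrees.

\subsection{Proof Overview}
Our outline is that of Raz and Safra~\cite{RS}, also used in~\cite{MR}: we show that the consistency graph on the hyperplanes of a space is nearly transitive, glue its cliques into polynomials, and repeat one dimension higher. Our tools for proving near transitivity are weighted interpolation and Hensel lifting. These come from the analysis of line tests~\cite{AS,HKSS}, and algebraic ideas from that setting were brought to planes in~\cite{BR}. Interpolating on a few subspaces and propagating to the rest appears in~\cite{DKTZ,HKKSS}, and lifting from a line rather than from a point appears in~\cite{HKKSS}. The new ingredients are a lifting argument at \emph{singular} points, which counts multiplicities in the spirit of~\cite{DKSS}, and an induction whose total loss does not depend on $n$.

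\paragraph{High level description.}
After homogenizing, planes and cubes become linear subspaces of dimension $k=3$ and $k=4$. Put $\delta_k=\sqrt{d/q^{k-1}}$. As in~\cite{BDN}, we first replace the cube versus cube test by the test in which the two cubes share only a line. This costs $1/(q+1)$, and it is the source of the term $1/q$ in Theorem~\ref{th:main}. Both theorems then follow from one statement: the acceptance probability on lines is at most $\agr(T)+O(\delta_k)$.

To prove it, we show that the hyperplanes of a $(k+1)$-dimensional space can be split into classes, each explained by one polynomial, so that only an $O(k\delta_k)$ fraction of pairs are consistent and lie in different classes. Choosing the polynomial of a random hyperplane gives a table in dimension $k+1$ that induces almost the same answers on small subspaces. The errors decay geometrically with the dimension, so we can continue until we hold a distribution over global polynomials.

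\paragraph{A more detailed description.}
Join two of the $M$ hyperplanes if their entries agree on their intersection, and consider a subgraph of minimum degree $\Delta$. Interpolation gives a polynomial $Q(x,z)$ of weighted degree $D\approx dM/\Delta$ such that $z=T(H)$ is a root of $Q$ on every hyperplane $H$ of the subgraph. One would like to lift these roots from a point at which $\partial_zQ\neq0$. For planes with agreement below $d/q$, however, $D$ exceeds $q$ and there may be no such point over $\Ff_q$.

We therefore take adjacent hyperplanes $H,H_1$, and a hyperplane $X$ of $H\cap H_1$ along which $\partial_zQ$ vanishes to some order $\mu$. If many neighbors of $H$ contain $X$, then many of them lie in one pencil. We glue $2\mu+1$ members of that pencil into an approximate root of $Q$, which is accurate enough to force all but $O(\mu q)$ of the neighbors through $X$ to be adjacent to $H_1$. The orders $\mu$ add up to at most $D$, so $H_1$ misses only $O(qD)$ neighbors of $H$. The neighborhood of $H$ is thus almost a clique once $\Delta\gg qD$, that is, once $\Delta/M\gg\delta_k$. A Berlekamp--Welch argument~\cite{WB} and a divisibility lemma in the style of Polishchuk and Spielman~\cite{PS} turn it into a polynomial.

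\section{Preliminaries}
\subsection{Notations}\label{sec:notation}
From now on subspaces are linear unless stated otherwise. Polynomials on a subspace are formal, and ``vanishes on $Y$'' means that the restriction to $Y$ is the zero polynomial. A \emph{form} is a homogeneous polynomial, and $0$ is a form of every degree. We write
\[
[j]=\frac{q^j-1}{q-1},\qquad \nu_j(D)=\binom{D+j-1}{j-1},\qquad \delta_j=\sqrt{\frac d{q^{j-1}}},
\]
with $\nu_j(D)=0$ for $D<0$. Thus $q^{j-1}\le[j]\le2q^{j-1}$, the forms of degree $D$ in $j$ variables make up a space of dimension $\nu_j(D)$, and $\sum_{t\le D}\nu_j(t)=\nu_{j+1}(D)$.

Let $m=n+1$. A \emph{$j$-table} $\tau$ assigns to each $j$-dimensional subspace $V\subseteq\Ff_q^m$ a probability distribution $\tau(V,\cdot)$ over forms of degree $d$ on $V$. If all of these are point masses, we call the table \emph{deterministic}, denote its entries by $T(V)$, and let $\agr(T)$ be the maximum of $\Pr_V[T(V)=g|_V]$ over forms $g$ of degree $d$. An $m$-table is just a distribution over global forms. For real functions $u,v$ of pairs $(V,f)$ with $\dim V=j$, and for $Y$ of dimension $r\le j$, define
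\[
\langle u,v\rangle=\E_V\sum_fu(V,f)v(V,f),\qquad (R_ru)(Y,h)=\E_{V\supseteq Y}\ \sum_{f:\,f|_Y=h}u(V,f).
\]
The operator $R_r$ maps $j$-tables to $r$-tables, and $R_rR_s=R_r$ for $r\le s$. The quantity $\alpha_r(T)=\|R_rT\|^2$ is the probability that the entries of two independent subspaces containing a random $r$-dimensional $Y$ agree on $Y$.

Identify $\Ff_q^n$ with $\{x_0=1\}\subseteq\Ff_q^m$. Affine subspaces of dimension $k-1$ correspond to $k$-dimensional subspaces not contained in $\{x_0=0\}$, and polynomials of degree at most $d$ correspond to forms of degree $d$. As $d<q$, such polynomials are equal as functions only if they are equal formally. So a planes table or a cubes table $T$ is the affine part of a deterministic $k$-table $T^*$, with $k=3$ or $k=4$ respectively, whose other entries are arbitrary. A random $r$-dimensional subspace lies in $\{x_0=0\}$ with probability at most $q^{-r}$, and hence
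\begin{equation}\label{eq:affine}
|\eps(T)-\alpha_{k-1}(T^*)|\le q^{-(k-1)},\qquad |\agr(T)-\agr(T^*)|\le q^{-k}.
\end{equation}

\subsection{Sampling by Subspaces}
\begin{lemma}\label{lm:sz}
A nonzero form of degree $d$ on $V$ vanishes on a random $r$-dimensional subspace of $V$ with probability at most $2d/q^r$.
\end{lemma}
\begin{proof}
Reach the subspace by repeatedly passing to a random hyperplane. A nonzero form of degree $d$ in $i+1$ variables vanishes on at most $d$ of the $[i+1]\ge q^i$ hyperplanes, and $\sum_{i\ge r}d/q^i\le2d/q^r$.
\end{proof}

\begin{lemma}\label{lm:restrict}
If $\sigma,\sigma'$ are $s$-tables and $r\le s$, then $\|R_r(\sigma-\sigma')\|^2\le\|\sigma-\sigma'\|^2+4d/q^r$.
\end{lemma}
\begin{proof}
Let $u=\sigma-\sigma'$. By convexity,
\[
\|R_ru\|^2\le\E_V\sum_{f,f'}u(V,f)\,u(V,f')\Pr_{Y\subseteq V}\big[f|_Y=f'|_Y\big].
\]
The terms with $f=f'$ give $\|u\|^2$. For the others, use $u(V,f)u(V,f')\le\sigma(V,f)\sigma(V,f')+\sigma'(V,f)\sigma'(V,f')$ and Lemma~\ref{lm:sz}.
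\end{proof}

\begin{lemma}\label{lm:sample}
Let $\phi$ be a real function on the projective points of a vector space, and let $Z$ be a random $s$-dimensional subspace. Then the average of $\phi$ over the points of $Z$ has variance at most $\mathrm{Var}(\phi)/[s]$.
\end{lemma}
\begin{proof}
Assume that $\E\phi=0$. Two independent points $x,x'$ of $Z$ coincide with probability $1/[s]$. Otherwise they are a uniformly random pair of distinct points, and for such a pair $\E[\phi(x)\phi(x')]\le0$.
\end{proof}

The next lemma is a version of the comparison between tests in~\cite{BDN}, with an explicit error term.

\begin{lemma}\label{lm:compare}
Every deterministic $4$-table satisfies $\alpha_3(T)\le\alpha_2(T)+1/(q+1)$.
\end{lemma}
\begin{proof}
Fix $Y$ of dimension $2$. The subspaces $Z\supset Y$ of dimension $3$ and $V\supset Y$ of dimension $4$ are the projective points and lines of $\Ff_q^m/Y$. By Lemma~\ref{lm:sample}, the averaging operator from points to lines has norm at most $(q+1)^{-1/2}$ on functions of mean zero, and so does its adjoint. Let $\psi_h(V)$ indicate that $T(V)|_Y=h$. Then
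\[
\E_Z\Big(\E_{V\supset Z}\psi_h(V)\Big)^2\le(\E\psi_h)^2+\frac{\E\psi_h}{q+1}.
\]
Sum over $h$ and average over $Y$. The right side becomes $\alpha_2(T)+1/(q+1)$. The left side becomes the probability that two entries containing $Z$ agree on a random $Y\subset Z$, which is at least $\alpha_3(T)$.
\end{proof}

\subsection{Orders of Vanishing and Divisibility}
For subspaces $X\subsetneq V$ and a polynomial $f$ on $V$, let $\ord_Xf$ be the largest $i$ such that $f$ lies in the $i$-th power of the ideal of $X$, with $\ord_X0=\infty$. The order is additive on products, and it cannot decrease when $f$ is restricted to a subspace containing $X$. If $f\ne0$, then the sum of $\ord_Xf$ over all hyperplanes $X$ of $V$ is at most $\deg f$, by unique factorization.

\begin{lemma}\label{lm:special}
Suppose that $X$ has codimension $2$ in $V$ and that $\ord_Xf\le\mu$. Then at most $\mu$ hyperplanes $L$ of $V$ containing $X$ satisfy $\ord_X(f|_L)>\mu$.
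\end{lemma}
\begin{proof}
Take coordinates $(y,u,v)$ with $X=\{u=v=0\}$. The part of $f$ of lowest degree in $(u,v)$ is a nonzero binary form of degree at most $\mu$ over $\Ff_q(y)$. Each $L$ as in the statement gives a different projective root of it.
\end{proof}

We use B\'ezout's theorem in the following form (see~\cite[Chapters 1, 2 and 8]{Ful}). Let $\mathcal V$ be an irreducible projective hypersurface over an algebraically closed field. Each form $F$ that does not vanish on $\mathcal V$ defines a cycle $\Div(F)$, which is a nonnegative integer combination of the irreducible components of $\mathcal V\cap\{F=0\}$ and depends only on $F$ modulo the ideal of $\mathcal V$. It has degree $\deg F\cdot\deg\mathcal V$, and $\Div(FF')=\Div(F)+\Div(F')$.

\begin{lemma}\label{lm:divide}
Let $A,B$ be coprime forms on a space $W$ over $\Ff_q$ of dimension at least $3$, with $B$ nonconstant. Then $B|_H$ divides $A|_H$ for at most $(q+1)\deg A$ hyperplanes $H$ of $W$.
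\end{lemma}
\begin{proof}
Let $\mathcal V$ be an irreducible component of $\{B=0\}$ over $\overline{\Ff}_q$. By coprimality, $A$ does not vanish on $\mathcal V$. If $H=\{\ell=0\}$ is as in the statement, then $A=BF+\ell F'$ for some forms $F,F'$. Hence $A=\ell F'$ on $\mathcal V$, and $\Div(\ell)\le\Div(A)$. Each component of $\Div(A)$ has codimension $2$ in projective space, so the linear forms vanishing on it make up a space of dimension at most $2$. It therefore lies in at most $q+1$ hyperplanes defined over $\Ff_q$. Summing over $H$ gives $\sum_H\Div(\ell)\le(q+1)\Div(A)$, and we compare degrees.
\end{proof}

\section{The Main Argument}
In Sections~\ref{sec:interp}--\ref{sec:glue} we fix a space $W$ of dimension $k+1$, where $k\ge3$ is arbitrary, and a form $T(H)$ of degree $d$ on each of its $M=[k+1]$ hyperplanes. Distinct hyperplanes are \emph{adjacent}, or \emph{neighbors}, written $H\sim H'$, if $T(H)$ and $T(H')$ agree on $H\cap H'$. A \emph{face} of $H$ is a hyperplane of $H$. Every face of $H$ lies in exactly $q$ other hyperplanes of $W$. The goal of these three sections is the following statement.

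\begin{theorem}\label{th:glue}
There are forms $G_H$ of degree $d$ on $W$, with $G_H|_H=T(H)$, such that for a uniformly random pair of distinct hyperplanes,
\[
\Pr_{H,H'}\big[H\sim H'\text{ and }G_H\ne G_{H'}\big]\le120k\delta_k.
\]
\end{theorem}

Set $\Delta=40k\sqrt{dqM}$ and $D=\lfloor11k^2dM/\Delta\rfloor$. Call a nonempty set $S$ of hyperplanes \emph{dense} if each of its members has at least $\Delta$ neighbors in $S$. If a dense set exists, then $\Delta<M$, and so
\begin{equation}\label{eq:params}
11k^2d\le D\le\frac{\Delta}{100q}.
\end{equation}
We fix a dense set $S$, and show that a single form agrees with at least $\Delta/3$ of its members.

\subsection{Interpolating a Dense Set}\label{sec:interp}
Consider polynomials $Q(x,z)$, where the coordinates $x$ of $W$ have weight $1$ and $z$ has weight $d$. We say that $Q$ \emph{annihilates} $H$ if $Q(x,T(H))$ vanishes on $H$.

\begin{lemma}\label{lm:interp}
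Some nonzero weighted homogeneous $Q$ of degree $D$ annihilates every $H\in S$.
\end{lemma}
\begin{proof}
Let $s=D+1$, and order $S$ uniformly at random. Call $H$ a \emph{seed} if at most $D$ of its faces lie in an earlier neighbor. We first show that seeds are rare.

Classify the neighbors of $H$ in $S$ by the face in which they meet $H$. Each class has size at most $q$, and $q\le\Delta/(4s)$ by~\eqref{eq:params}. Merging classes greedily, we can form $2s$ disjoint groups, each a union of classes, of sizes between $\Delta/(4s)$ and $\Delta/(2s)$. If $H$ is a seed, then it precedes all members of at least $s$ groups. For a given group this has probability at most $4s/\Delta$, so by Markov's inequality $H$ is a seed with probability at most $8s/\Delta$. Fix an order with at most $8sM/\Delta$ seeds.

Annihilating a seed imposes at most $\nu_k(D)$ linear conditions on $Q$. Since $\nu_{k+1}$ is nondecreasing, the number of coefficients of $Q$ is
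\[
\sum_{i\ge0}\nu_{k+1}(D-id)\ge\frac{\nu_{k+2}(D)}d=\frac{(D+k)(D+k+1)}{k(k+1)d}\,\nu_k(D)>\frac{8sM}{\Delta}\,\nu_k(D),
\]
where we used $s>11k^2dM/\Delta\ge8k(k+1)dM/\Delta$. So some $Q\ne0$ annihilates all seeds. Now suppose that $H$ is not a seed and that $Q$ annihilates all earlier hyperplanes. The form $Q(x,T(H))$ on $H$ has degree $D$ and vanishes on more than $D$ faces, so it is zero. The lemma follows by induction along the order.
\end{proof}

Replace $Q$ by a nonzero weighted homogeneous polynomial of least degree that annihilates all of $S$. It involves $z$, because a nonzero form of degree at most $D$ cannot vanish on $|S|>D$ hyperplanes. Let $\rho\ge1$ be the largest power of the characteristic that divides all exponents of $z$ in $Q$, and write $Q(x,z)=P(x,z^\rho)$. Then $P(x,w)$ has a nonzero derivative $\partial_wP$. For $H\in S$, define forms on $H$ by
\[
t_H=T(H)^\rho,\qquad E_H=(\partial_wP)(x,t_H).
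\]
We record their properties.
\begin{itemize}
\item We have $P(x,t_H)=0$ on $H$, and $\deg E_H\le D$.
\item Distinct $H,H'\in S$ are adjacent if and only if $t_H=t_{H'}$ on $H\cap H'$, since raising to the power $\rho$ is injective. In that case $E_H=E_{H'}$ on $H\cap H'$.
\item Some $H\in S$ has $E_H\ne0$. Otherwise $(\partial_wP)(x,z^\rho)$ would contradict the minimality of $Q$.
\end{itemize}
Finally, Taylor expansion gives, for every subspace $Z\subseteq H\in S$ and every polynomial $f$ on $Z$,
\begin{equation}\label{eq:taylor}
P(x,f)=(f-t_H)\,\Phi\quad\text{on }Z,\qquad\text{where }\Phi\equiv E_H\pmod{f-t_H}.
\end{equation}

\subsection{Neighborhoods are Almost Cliques}\label{sec:clique}
We begin by gluing hyperplanes that belong to one pencil. The result will serve as an approximate root of $P$.

\begin{lemma}\label{lm:pencil}
Let $H^0,\dots,H^{b-1}\in S$ be distinct hyperplanes with a common face $L$, on which their entries agree. Suppose that $E_{H^0}|_L\ne0$. Then there is a polynomial $G$ on $W$ such that $G|_{H^i}=t_{H^i}$ for all $i$. Moreover, $\ord_XP(x,G)\ge b$ for every subspace $X\subseteq L$.
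\end{lemma}
\begin{proof}
Write $H^i=\{\ell_i=0\}$, and start with any extension $G$ of $t_{H^0}$. Suppose that $G$ is correct on $H^0,\dots,H^{j-1}$, where $j\ge1$. Then $\ell_0\cdots\ell_{j-1}$ divides $P(x,G)$. On $H^j$, this product is a nonzero scalar times $u^j$, where $u$ is a linear form defining $L$. Apply~\eqref{eq:taylor} on $H^j$ with $f=G$. Since $G=t_{H^j}$ on $L$, we have $\Phi|_L=E_{H^0}|_L\ne0$, so $u$ does not divide $\Phi$. Hence $u^j$ divides $G-t_{H^j}$ on $H^j$, and subtracting a suitable multiple of $\ell_0\cdots\ell_{j-1}$ makes $G$ correct on $H^j$ too. At the end, $P(x,G)$ is divisible by $b$ linear forms that vanish on $L$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{lm:transitive}
Let $H,H_1\in S$ be adjacent, put $L_1=H\cap H_1$, and suppose that $E_H|_{L_1}\ne0$. Then at most $4qD$ neighbors $H_2\in S\setminus\{H_1\}$ of $H$ are not adjacent to $H_1$.
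\end{lemma}
\begin{proof}
Call such an $H_2$ \emph{bad}. A neighbor of $H$ that contains $L_1$ is not bad, so every bad $H_2$ meets $L_1$ in a hyperplane $X$ of $L_1$. Fix $X$ and let $\mu=\ord_X(E_H|_{L_1})$. These orders add up to at most $D$ as $X$ varies, so it suffices to show that at most $4\mu q$ bad hyperplanes meet $L_1$ in $X$.

Call a face $L\supset X$ of $H$ \emph{special} if $\ord_X(E_H|_L)>\mu$, and define the special faces of $H_1$ in the same way using $E_{H_1}$. The two forms agree on $L_1$, which is therefore not special, and both have order at most $\mu$ along $X$. By Lemma~\ref{lm:special}, each of $H$ and $H_1$ has at most $\mu$ special faces. So at most $2\mu q$ bad hyperplanes contain a special face. We bound the number of the remaining ones in two cases.

\medskip\noindent\emph{Case 1: every non-special face $L\supset X$ of $H$ lies in fewer than $2\mu$ neighbors of $H$ in $S$.} Apart from $L_1$, there are $q$ faces of $H$ containing $X$. Hence at most $2\mu q$ bad hyperplanes remain.

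\medskip\noindent\emph{Case 2: some non-special face $L\supset X$ of $H$ lies in at least $2\mu$ neighbors of $H$ in $S$.} This includes the case $\mu=0$. We show that no bad hyperplane remains. As $L$ is not special, $E_H|_L\neq0$. Applying Lemma~\ref{lm:pencil} to $H$ and $2\mu$ of these neighbors, we get $G$ with
\[
G|_H=t_H,\qquad \ord_XP(x,G)\ge2\mu+1.
\]
Let $H'\in S$ be any neighbor of $H$ such that $L'=H\cap H'$ contains $X$ and is not special. Apply~\eqref{eq:taylor} on $H'$ with $f=G$. Since $G=t_{H'}$ on $L'$, we have $\Phi|_{L'}=E_H|_{L'}$, and so $\ord_X\Phi\le\mu$. Therefore
\begin{equation}\label{eq:close}
\ord_X\big(G|_{H'}-t_{H'}\big)\ge\mu+1.
\end{equation}
Now let $H_2\in S$ be a neighbor of $H$ that meets $L_1$ in $X$ and contains no special face, and put $Z=H_1\cap H_2$. Inequality~\eqref{eq:close} holds for both $H_1$ and $H_2$, so the difference $t_{H_2}-t_{H_1}$ on $Z$ has order at least $\mu+1$ along $X$. By~\eqref{eq:taylor},
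\[
0=P(x,t_{H_2})=(t_{H_2}-t_{H_1})\,\Phi\quad\text{on }Z,\qquad \Phi\equiv E_{H_1}\pmod{t_{H_2}-t_{H_1}}.
\]
The face $Z$ of $H_1$ is not special, so $\ord_X(E_{H_1}|_Z)\le\mu$, which forces $\Phi\ne0$. Thus $t_{H_2}=t_{H_1}$ on $Z$, and $H_2$ is not bad.
\end{proof}

\paragraph{Concluding this section.} Choose $H\in S$ with $E_H\ne0$, and let $K$ be the set of its neighbors $H_1\in S$ with $E_H|_{H\cap H_1}\ne0$. The form $E_H$ vanishes on at most $D$ faces, so $|K|\ge\Delta-qD\ge0.99\Delta$. By Lemma~\ref{lm:transitive}, each member of $K$ is adjacent to all but at most $4qD\le0.04\Delta$ of the others.

\subsection{From Almost Cliques to Polynomials}\label{sec:glue}
\begin{lemma}\label{lm:poly}
There is a form $G$ of degree $d$ on $W$ such that $G|_H=T(H)$ for at least $\Delta/3$ hyperplanes $H\in K$.
\end{lemma}
\begin{proof}
Let $e=4kd$. By~\eqref{eq:params}, $e\le D/8$ and $qe\le\Delta/800$. Given distinct $H_1,\dots,H_j\in K$ with $j\le3e$, and any other $H\in K$, let $c_j(H)$ be the number of distinct faces $H\cap H_i$ with $i\le j$ and $H\sim H_i$. Set $c_j(H_i)=0$ for $i\le j$. Two indices $i\neq i'$ give the same face only if $H\supset H_i\cap H_{i'}$, which holds for at most $q$ choices of $H$. Hence
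\begin{equation}\label{eq:faces}
\E_{H\in K}c_j(H)\ge\frac{j(|K|-4qD-j)-j^2q/2}{|K|}\ge\frac{2j}3.
\end{equation}
We may thus choose distinct $H_1,\dots,H_{3e}\in K$ one after another so that $c_j(H_{j+1})\ge2j/3$ for $0\le j<3e$.

We look for forms $A,B$ on $W$, of degrees $e$ and $e-d$, such that
\begin{equation}\label{eq:bw}
A|_H=B|_H\cdot T(H)
\end{equation}
for $H=H_1,\dots,H_{3e}$. The number of unknowns is
\[
\nu_{k+1}(e)+\nu_{k+1}(e-d)=\nu_{k+1}(e)\Big(1+\prod_{i=1}^k\Big(1-\frac d{e+i}\Big)\Big)\ge\frac74\,\nu_{k+1}(e).
\]
If~\eqref{eq:bw} holds for $H_1,\dots,H_j$, then the form $A-B\,T(H_{j+1})$ on $H_{j+1}$ is divisible by a fixed product of $c_j(H_{j+1})$ linear forms. So $H_{j+1}$ adds at most $\nu_k(e-\lceil2j/3\rceil)$ independent conditions. For each $c\ge0$, at most $\frac32(c+1)$ indices $j\ge0$ have $\lceil2j/3\rceil\le c$, and $\nu_k(e-c)$ is nonincreasing in $c$. Summation by parts therefore bounds the total number of conditions by $\frac32\sum_{c\ge0}\nu_k(e-c)=\frac32\nu_{k+1}(e)$. Hence there is a solution $(A,B)\ne(0,0)$.

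Equation~\eqref{eq:bw} then holds for every $H\in K$ with $c_{3e}(H)>e$, because $A-B\,T(H)$ vanishes on more than $e$ faces of $H$. By~\eqref{eq:faces} and the bound $c_{3e}\le3e$, these make up at least half of $K$. In particular $B\ne0$, as otherwise $A$ would vanish on more than $e$ hyperplanes and be zero too. Divide $A$ and $B$ by their greatest common divisor, and discard the at most $e$ hyperplanes on which this divisor vanishes. Equation~\eqref{eq:bw} still holds for at least $|K|/2-e\ge\Delta/3>(q+1)e$ hyperplanes. By Lemma~\ref{lm:divide}, $B$ is now a nonzero constant, and we take $G=A/B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:glue}]
Initially all hyperplanes are unassigned. As long as the unassigned hyperplanes contain a dense set, Lemma~\ref{lm:poly} gives a form $G$ that agrees with at least $\Delta/3$ of them. We then set $G_H=G$ for \emph{every} unassigned $H$ with $G|_H=T(H)$. There are at most $3M/\Delta$ such rounds. When they are over, we let $G_H$ be an arbitrary extension of $T(H)$ for each remaining $H$.

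If $H$ is still unassigned after the round of $G$, then $T(H)\neq G|_H$, so the two agree on at most $d$ faces. Hence $H$ has at most $dq$ neighbors among the hyperplanes assigned in that round. Over all rounds, this accounts for at most $3dqM^2/\Delta\le\Delta M/100$ edges. The hyperplanes left at the end contain no dense set. They can be deleted one at a time, each with fewer than $\Delta$ edges, so they span at most $\Delta M$ edges. Every edge with $G_H\ne G_{H'}$ has now been counted. As $M\ge15$ and $M\ge q^k$, the probability in the theorem is at most $1.01\Delta M/\binom M2\le3\Delta/M\le120k\delta_k$.
\end{proof}

\subsection{Raising the Dimension}
We return to tables over $\Ff_q^m$. Theorem~\ref{th:glue} lets us raise the dimension of a table by one, while hardly changing the answers that it induces on small subspaces.

\begin{lemma}\label{lm:lift}
Let $3\le j<m$ and $1\le r<j$. For every $j$-table $\tau$ there is a $(j+1)$-table $\tau'$ such that
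\[
\|R_r\tau-R_r\tau'\|^2\le q^{-(j-r)}+120j\delta_j+4d/q^r.
\]
\end{lemma}
\begin{proof}
For $W$ of dimension $j+1$, draw $T(H)$ from $\tau(H,\cdot)$ for each hyperplane $H$ of $W$, and apply Theorem~\ref{th:glue}. Let $\tau'(W,\cdot)$ be the distribution of $G_H$, over the choice of $T$ and of a uniformly random $H$. With $W$ and $T$ fixed, and for $Y\subset W$ of dimension $r$, put
\[
a(G)=\Pr_{H\subset W}[G_H=G],\qquad a_Y(G)=\Pr_{Y\subset H\subset W}[G_H=G].
\]
Since $G_H$ extends $T(H)$,
\[
(R_r\tau-R_r\tau')(Y,h)=\E_{W\supset Y}\ \E_T\sum_{G:\,G|_Y=h}\big(a_Y(G)-a(G)\big).
\]
By convexity, it is enough to bound $\E_{Y\subset W}\sum_h\big(\sum_{G|_Y=h}(a_Y(G)-a(G))\big)^2$ for fixed $W$ and $T$. Expanding the square and dropping negative terms, we see that this is at most
\[
\sum_G\E_Y\big(a_Y(G)-a(G)\big)^2+\E_Y\sum_{\substack{G\ne G'\\G|_Y=G'|_Y}}a(G)a(G')+\E_Y\sum_{\substack{G\ne G'\\G|_Y=G'|_Y}}a_Y(G)a_Y(G').
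\]
The hyperplanes containing $Y$ are the points of a random $(j+1-r)$-dimensional subspace of the dual of $W$. By Lemma~\ref{lm:sample}, the first term is at most $\sum_Ga(G)/[j+1-r]\le q^{-(j-r)}$. By Lemma~\ref{lm:sz}, the second term is at most $2d/q^r$.

The third term is the probability that independent $H,H'\supset Y$ satisfy $G_H\ne G_{H'}$ and $T(H)|_Y=T(H')|_Y$. This requires $H\ne H'$. Given that, the pair $(H,H')$ is uniform among distinct pairs, and $Y$ is a uniform subspace of $H\cap H'$. Adjacent pairs contribute at most $120j\delta_j$ by Theorem~\ref{th:glue}, and non-adjacent pairs contribute at most $2d/q^r$ by Lemma~\ref{lm:sz}.
\end{proof}

For fixed $r$, the term $4d/q^r$ would be paid once in every dimension. To avoid this, we let $r$ grow with $j$.

\begin{lemma}\label{lm:global}
Let $k\in\{3,4\}$. For every $k$-table $\tau$ there is a distribution $\pi$ over forms of degree $d$ on $\Ff_q^m$ such that $\|R_2\tau-R_2\pi\|^2=O(\delta_k)$.
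\end{lemma}
\begin{proof}
Let $r_j=\lceil j/2\rceil$, so that $r_k=2$. As $d<q$, both $q^{-(j-r_j)}$ and $d/q^{r_j}$ are at most $\delta_j$. Starting from $\tau_k=\tau$, Lemma~\ref{lm:lift} gives $j$-tables $\tau_j$ for $k\le j\le m$ with
\[
\|R_{r_j}\tau_j-R_{r_j}\tau_{j+1}\|^2\le122j\delta_j.
\]
Let $\pi=\tau_m$ and $\beta_j=\|R_{r_j}\tau_j-R_{r_j}\pi\|$, so that $\beta_m=0$. Applying Lemma~\ref{lm:restrict} to $R_{r_{j+1}}\tau_{j+1}$ and $R_{r_{j+1}}\pi$ gives $\|R_{r_j}\tau_{j+1}-R_{r_j}\pi\|\le\beta_{j+1}+2\sqrt{\delta_j}$. By the triangle inequality, $\beta_j\le\beta_{j+1}+13\sqrt{j\delta_j}$, and hence
\[
\beta_k\le13\sqrt{\delta_k}\,\sum_{j\ge k}\sqrt j\;q^{-(j-k)/4}=O\big(\sqrt{\delta_k}\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:planes}}
It remains to extract a single polynomial from $\pi$.

\begin{lemma}\label{lm:final}
Let $k\in\{3,4\}$. Every deterministic $k$-table satisfies $\alpha_2(T)\le\agr(T)+O(\delta_k)$.
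\end{lemma}
\begin{proof}
Take $\pi$ from Lemma~\ref{lm:global}, and let $a(g)=\Pr_V[T(V)=g|_V]$. By Lemma~\ref{lm:sz}, we have $\langle R_2T,R_2\pi\rangle\le\sum_g\pi(g)a(g)+2d/q^2$, and $d/q^2\le\delta_k$. Also $\|R_2\pi\|^2\ge\sum_g\pi(g)^2$. Therefore
\begin{equation}\label{eq:expand}
\alpha_2(T)=\|R_2T-R_2\pi\|^2+2\langle R_2T,R_2\pi\rangle-\|R_2\pi\|^2\le\sum_g\pi(g)\big(2a(g)-\pi(g)\big)+O(\delta_k).
\end{equation}
Let $\theta=2\delta_k$, and let $g_1,\dots,g_b$ be the forms with $a(g_i)\ge\theta$. All other forms contribute at most $2\theta$ to the sum in~\eqref{eq:expand}, and $g_i$ contributes at most $a(g_i)^2$. We may assume that $b\ge1$, so $\theta\le1$.

Let $p_i$ be the fraction of entries that agree with $g_i$ and with no earlier form in the list, so $\sum_ip_i\le1$. By Lemma~\ref{lm:sz}, two distinct forms agree on a random $V$ with probability at most $2d/q^k\le\theta^2/4$. Thus
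\[
a(g_i)\le p_i+(i-1)\theta^2/4.
\]
If $b\ge\lceil2/\theta\rceil$, then summing over the first $\lceil2/\theta\rceil\le 3/\theta$ indices would give $2\le1+3/4$. Hence $b<2/\theta$. It follows that $a(g_i)\le p_i+\theta/2$ and $\sum_ia(g_i)\le3/2$, and so
\[
\sum_ia(g_i)^2\le\agr(T)\sum_ip_i+\frac\theta2\sum_ia(g_i)\le\agr(T)+\theta.\qedhere
\]
\end{proof}

If $T$ is a planes table, then~\eqref{eq:affine} and Lemma~\ref{lm:final} give $\eps(T)\le\agr(T)+O(\delta_3)$, which is Theorem~\ref{th:planes}. If $T$ is a cubes table, we use Lemma~\ref{lm:compare} as well:
\[
\eps(T)\le\alpha_3(T^*)+q^{-3}\le\alpha_2(T^*)+\frac1{q+1}+q^{-3}\le\agr(T)+\frac1q+O(\delta_4).
\]
This proves Theorem~\ref{th:main}.\qed

\section{Lower Bounds}
In this section we prove Theorem~\ref{th:lower}. By~\eqref{eq:affine} we may work with deterministic $k$-tables, and the following lemma reduces the problem to the case $m=k+1$.

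\begin{lemma}\label{lm:pullback}
For every deterministic $k$-table $T_0$ over $\Ff_q^{k+1}$ and every $m\ge k+1$, there is a deterministic $k$-table $T$ over $\Ff_q^m$ with $\alpha_{k-1}(T)\ge\alpha_{k-1}(T_0)-4/q^2$ and $\agr(T)\le\agr(T_0)+2/q^2$.
\end{lemma}
\begin{proof}
Fix a linear surjection $\varphi\colon\Ff_q^m\to\Ff_q^{k+1}$. Call $V$ \emph{regular} if $\varphi$ is injective on it. Set $T(V)=T_0(\varphi V)\circ\varphi$ for regular $V$, and $T(V)=0$ otherwise. A random $V$ fails to be regular with probability at most $[k]/q^{k+1}\le2/q^2$. Given that both queries are regular, the images under $\varphi$ of the three subspaces chosen by the test are distributed as in the test for $T_0$. This gives the first inequality. For the second, a uniformly random regular $V$ is a random hyperplane of a random complement of $\ker\varphi$, and on each such complement $T$ is a copy of $T_0$.
\end{proof}

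\paragraph{Cubes.} Assign to each hyperplane of $\Ff_q^5$ an independent, uniformly random form of degree $d$. Two distinct hyperplanes are adjacent with probability $q^{-\nu_3(d)}\le q^{-3}$. So for some outcome $T_0$, two independent hyperplanes are equal or adjacent with probability at most $2q^{-3}$. The hyperplanes that agree with a global form are pairwise adjacent, and hence $\agr(T_0)^2\le2q^{-3}$. On the other hand, $\alpha_3(T_0)\ge1/(q+1)$, since this is the probability that the two queries coincide. Lemma~\ref{lm:pullback} now gives the first item of Theorem~\ref{th:lower}.

\paragraph{Planes.} Let $q=q_0^2$. We use the classical Baer subgeometry; a different subfield construction is used in~\cite{HKKSS} for a derandomized line test. Call a subspace of $\Ff_q^4$ \emph{real} if it is spanned by vectors of $\Ff_{q_0}^4$. At most a $2/q_0^3$ fraction of the hyperplanes are real. Any other hyperplane $H$ is defined by a form $\ell_1+\omega\ell_2$, where $\omega\notin\Ff_{q_0}$ and $\ell_1,\ell_2$ are independent linear forms over $\Ff_{q_0}$. So it contains exactly one real $2$-dimensional subspace, namely $\Lambda_H=\{\ell_1=\ell_2=0\}$. We view $\Lambda_H$ as a line of $\mathbb P^3(\Ff_{q_0})$. Independently for each such $H$, choose a uniformly random linear form $\xi_H$ on $H$ with kernel $\Lambda_H$, and set $T_0(H)=\xi_H^d$. On real hyperplanes, set $T_0(H)=0$.

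By symmetry, $\Lambda_H$ is uniformly distributed when $H$ is a random non-real hyperplane. Two independent lines of $\mathbb P^3(\Ff_{q_0})$ are distinct and meet with probability
\[
\frac{q_0(q_0+1)^2}{(q_0^2+1)(q_0^2+q_0+1)}\ge\frac1{q_0}.
\]
Suppose that this happens for $\Lambda_H$ and $\Lambda_{H'}$. Then $H\cap H'$ contains their common point and equals neither of them. The restrictions of $\xi_H$ and $\xi_{H'}$ to $H\cap H'$ are therefore nonzero and proportional, and their ratio is uniform in $\Ff_q^*$. As $d$ divides $q-1$, their $d$-th powers agree with probability $d/(q-1)$. Since $\alpha_2(T_0)$ is at least the probability that two independent hyperplanes are adjacent, some choice of the forms $\xi_H$ gives
\[
\alpha_2(T_0)\ge\Big(1-\frac2{q_0^3}\Big)^2\cdot\frac1{q_0}\cdot\frac d{q-1}\ge\frac d{2q^{3/2}}.
\]

Conversely, let $H,H'$ be adjacent and non-real. The subspaces $H\cap H'$ and $\Lambda_H$ of $H$ share a nonzero vector. There $\xi_H$ vanishes, so $\xi_{H'}$ does too, and $\Lambda_H$ meets $\Lambda_{H'}$. Pairwise meeting lines of $\mathbb P^3(\Ff_{q_0})$ are concurrent or coplanar, so there are at most $q_0^2+q_0+1\le2q$ of them, and each lies in $q+1$ hyperplanes of $\Ff_q^4$. Hence $\agr(T_0)\le2q(q+1)/[4]+2/q_0^3=O(1/q)$. Lemma~\ref{lm:pullback} gives the second item of Theorem~\ref{th:lower}.\qed

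\begin{thebibliography}{99}
\bibitem{ALMSS} S. Arora, C. Lund, R. Motwani, M. Sudan and M. Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45(3), 1998.
\bibitem{AS} S. Arora and M. Sudan. Improved low-degree testing and its applications. \emph{Combinatorica}, 23(3), 2003.
\bibitem{BDN} A. Bhangale, I. Dinur and I. Livni Navon. Cube vs.\ cube low degree test. In \emph{ITCS}, 2017.
\bibitem{BR} A. Bhangale and S. Richelson. Plane vs.\ plane low degree test. ECCC TR25-126, 2025.
\bibitem{DKTZ} Q. Dao, S. D. Kominers, J. Thaler and K. Z. Zheng. Cube-root soundness is optimal for the line-versus-point test. ECCC TR26-147, revision 6, 2026. Earlier version by Kominers, Thaler and Zheng: Improved soundness for the line-versus-point test.
\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.}, 42(6), 2013.
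\bibitem{Ful} W. Fulton. \emph{Intersection Theory}. Springer, second edition, 1998.
\bibitem{HKKSS} P. Harsha, S. Kopparty, M. Kumar, R. Saptharishi and M. Sudan. On derandomizing the line-point low-degree test. arXiv:2611.09183, 2026.
\bibitem{HKSS} P. Harsha, M. Kumar, R. Saptharishi and M. Sudan. An improved line-point low-degree test. In \emph{FOCS}, 2024.
\bibitem{MZ} D. Minzer and K. Zheng. Approaching the soundness barrier: A near optimal analysis of the cube versus cube test. In \emph{SODA}, 2023. arXiv:2211.09341.
\bibitem{MR} D. Moshkovitz and R. Raz. Sub-constant error low degree test of almost-linear size. \emph{SIAM J. Comput.}, 38(1), 2008.
\bibitem{PS} A. Polishchuk and D. A. Spielman. Nearly-linear size holographic proofs. In \emph{STOC}, 1994.
\bibitem{RS} R. Raz and S. Safra. A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP. In \emph{STOC}, 1997.
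\bibitem{RSu} R. Rubinfeld and M. Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM J. Comput.}, 25(2), 1996.
\bibitem{WB} L. R. Welch and E. R. Berlekamp. Error correction for algebraic block codes. US Patent 4,633,470, 1986.
\end{thebibliography}
\end{document}
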